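\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Lipschitz Symmetrizers and the Characterization of\\ Well Posed First Order Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A first order system which is well posed in $L^2$ has a bounded microlocal symmetrizer, and M\'etivier proved that a Lipschitz symmetrizer is sufficient. We prove that a Lipschitz symmetrizer is also \emph{necessary} when well posedness is required to be stable. An isotropic family of symbols $A(a,\xi)$ is well posed for all coefficient fields $a(t,x)$ if and only if it has a Lipschitz symmetrizer. An operator with time independent coefficients has one if and only if it remains well posed under convection. Next, an isotropic quasilinear system is well posed in $H^s$, $s>d/2+1$, if and only if it has a Lipschitz symmetrizer. Last, we show that without stability, the $L^2$ well posedness of a system with smooth coefficients can depend on the choice of the direction of time.
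\end{abstract}

\tableofcontents

\section{Introduction}

Consider the Cauchy problem for an $N\times N$ system on $[0,T]\times\RR^d$:
\begin{equation}\label{eqt}
\left\{\begin{aligned}
&Lu:=\D_tu+\sum_{j=1}^dA_j(t,x)\D_{x_j}u+B(t,x)u=f,\\
&u_{|t=0}=u_0 .
\end{aligned}\right.
\end{equation}
It is \emph{well posed in $L^2$} if for all $u_0\in L^2$ and $f\in L^1([0,T];L^2)$ it has a unique solution in $C^0([0,T];L^2)$, and
\begin{equation}\label{est}
\|u(t)\|_{L^2}\le C\|u(0)\|_{L^2}+C\int_0^t\|Lu(t')\|_{L^2}\,dt'.
\end{equation}
By Friedrichs' theorem \cite{Fr}, this holds whenever the $A_j$ are Lipschitz functions with values in the hermitian matrices. One would like to know which other classes of symbols have this property.

For constant coefficients the answer is the Kreiss matrix theorem \cite{Kr}: the symbol $A(\xi)=\sum\xi_jA_j$ must have a bounded symmetrizer. For variable coefficients this condition remains necessary (\cite{IP}), but it is no longer sufficient (\cite{St,M}).

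On the other side, it is classical that a smooth symmetrizer is sufficient. G.~M\'etivier \cite{M} proved that when $A_j\in W^{2,\infty}$, it is enough to have a symmetrizer which is Lipschitz in $(t,x,\xi)$. Examples in \cite{M,CM} show that this modulus of continuity cannot be relaxed in a general statement; see \cite{CDFM} for estimates with loss of derivatives. But examples do not tell what happens to a \emph{given} system with no Lipschitz symmetrizer, and some such systems are well posed (\cite{MN}, and Section~\ref{secex} below). To our knowledge, no general necessary condition bearing on the regularity of the symmetrizer has been available. In nonlinear applications, its smoothness is simply included in the definition of strong hyperbolicity, see the discussion in \cite{NOR}.

The main objective of this paper is to close this gap by proving converses of M\'etivier's theorem. They apply when well posedness is required for a class of coefficients, as it is in Friedrichs' theorem and in any quasilinear problem. The second objective is to show that some requirement of this kind is needed: for a single operator, $L^2$ well posedness is not preserved by a change of time.

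\bigbreak
We now state the results. A \emph{family of symbols} is $A(a,\xi)=\sum\xi_jA_j(a)$, where the matrices $A_j$ are $C^\infty$ on an open set $\Omega\subset\RR^m$. No hyperbolicity is assumed.

\begin{defi}
A symmetrizer is a hermitian matrix $S(a,\xi)$, homogeneous of degree $0$ in $\xi\ne0$, such that $SA$ is hermitian and, for each compact $\mathcal K\subset\Omega$, there is $c>0$ with $c\,\Id\le S\le c^{-1}\Id$ on $\mathcal K\times S^{d-1}$. It is \emph{Lipschitz} if it is Lipschitz continuous on these sets. It is \emph{Lipschitz in $a$} if on each of them $|S(a,\xi)-S(a',\xi)|\le C|a-a'|$.
\end{defi}

Local symmetrizers can be glued by partitions of unity, so these conditions are local.

\begin{defi}
The family is isotropic if there are smooth mappings $\sigma$ and $P$ from $SO(d)\times\Omega$ to $\Omega$ and to $GL_N(\CC)$ such that
\begin{equation}\label{iso}
A(a,R\xi)=P(R,a)^{-1}A(\sigma(R,a),\xi)P(R,a).
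\end{equation}
\end{defi}

This holds when the equations keep their form under rotations of the frame, and it is no restriction when $d=1$.

For $0<\alpha<1$, $C^{1,\alpha}$ denotes the space of bounded functions on $\RR^d$ whose gradient is bounded and uniformly $\alpha$-H\"older. An \emph{admissible field} is a Lipschitz mapping $a$ from $[0,T]\times\RR^d$ to a compact subset of $\Omega$, such that $a(t,\cdot)$ is bounded in some $C^{1,\alpha}$. We set $L_a=\D_t+A(a(t,x),\D_x)$.

\begin{theo}\label{main}
For an isotropic family, the following are equivalent.

i) There is a Lipschitz symmetrizer.

ii) $L_a$ is well posed in $L^2$ for every admissible field $a(t,x)$.

iii) $L_a$ is well posed in $L^2$ for every $a=a(t)\in C^1([0,1];\Omega)$.

\noindent When the $A_j$ are real analytic, they are also equivalent to

iv) $L_a+B$ is well posed in $C^\infty$ for every $a=a(t)\in C^1([0,1];\Omega)$ and every continuous matrix $B(t)$.

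\noindent For an arbitrary family, $i)\Rightarrow ii)\Rightarrow iii)$, and $iii)$ is equivalent to the existence of a symmetrizer which is Lipschitz in $a$. So is $iv)$ in the analytic case.
\end{theo}

In $iv)$ we mean that for $f=0$ and all $u_0\in C^\infty(\RR^d)$ there is a unique solution in $C^1([0,1];C^\infty(\RR^d))$. Thus, for analytic isotropic families, either there is never a loss of derivatives, or the loss is infinite for some coefficients.

Any family can be enlarged to the isotropic family $A(a,G\xi)$, with parameters $(a,G)\in\Omega\times GL_d(\RR)$, and one has a Lipschitz symmetrizer if and only if the other has. Hence:

\begin{cor}
An arbitrary family has a Lipschitz symmetrizer if and only if $\D_t+A\big(a(t,x),G(t,x)\D_x\big)$ is well posed in $L^2$ for all admissible fields $(a,G)$.
\end{cor}

There is also a characterization for one operator. Let $\mathcal V$ be the Fr\'echet space of real vector fields $v(t,x)$ which belong to $L^1([0,1];C^k_b(\RR^d))$ for all $k$.

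\begin{theo}\label{conv}
Let $A_j\in C^{1,\alpha}$ be independent of time. Then $A(x,\xi)$ has a symmetrizer which is bounded, uniformly positive and Lipschitz on $\RR^d\times S^{d-1}$ if and only if $\D_t+v\cdot\nabla_x+A(x,\D_x)$ is well posed in $L^2$ for all $v\in\mathcal V$.
\end{theo}

The second main result concerns quasilinear systems, with $\Omega\subset\RR^N$ and real $A_j$:
\begin{equation}\label{ql}
\D_tu+\sum_{j=1}^dA_j(u)\D_{x_j}u=f,\qquad u_{|t=0}=u_0 .
\end{equation}
Well posedness in $H^s$ is understood in Hadamard's sense. Let $\underline u\in\Omega$, let $u_0\in\underline u+H^s$ take its values in $\Omega$, and let $f\in L^1([0,1];H^s)$. We require that there is $T>0$ such that for all data near $(u_0,f)$ there is a solution in $\underline u+C^0([0,T];H^s)$, which is unique on each subinterval $[0,T']$ and depends continuously on the data.

\begin{theo}\label{thql}
Let $s>d/2+1$. An isotropic system \eqref{ql} is well posed in $H^s$ if and only if it has a Lipschitz symmetrizer. For an arbitrary system, a Lipschitz symmetrizer is sufficient, and a symmetrizer which is Lipschitz in $u$ is necessary.
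\end{theo}

In particular, for isotropic systems the answer does not depend on $s$, and for polynomial ones it is given by an algebraic test (Remark~\ref{remalg}).

M\'etivier also proved in \cite{M} that the existence of a bounded, continuous, Lipschitz or smooth symmetrizer is independent of the direction of time in the cone of hyperbolicity. Our third result shows that no condition with this invariance is equivalent to the well posedness of a single operator.

\begin{theo}\label{thtime}
There is a $3\times3$ system in the variables $(t,x,y)$, with real coefficients which are bounded with all their derivatives, such that the directions $dt+\eps\,dx$, $|\eps|<1$, belong to the same cone of hyperbolicity, and

i) for $0<|\eps|<1$, the Cauchy problem with time variable $t+\eps x$ is well posed in $L^2$;

ii) with time variable $t$, it is not well posed in $L^2$ on any interval $[0,T]$.
\end{theo}

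The necessary conditions are proved in Section~\ref{secnec}. We regard the coefficients as controls. The largest amplification which can be produced from a vector defines a norm, and the inertia tensor of the dual unit ball is an approximate symmetrizer. Norms of this kind go back to \cite{RS,Ba}. They were compared with quadratic norms in \cite{AS} by means of John's ellipsoid, and the inertia ellipsoid underlies the Binet--Legendre metric of Finsler geometry \cite{MT}. Here, hyperbolicity implies that volumes are preserved, and this turns one sided bounds into two sided ones.

The sufficient condition of \cite{M} requires $W^{2,\infty}$ coefficients, which is too much for Theorems~\ref{main}, \ref{conv} and \ref{thql}. We extend it in Section~\ref{secsuf}, using a different quantization. We do not know whether $ii)$ of Theorem~\ref{main} extends to fields which are only Lipschitz in $x$ when $d\ge2$. Theorems~\ref{thql} and \ref{thtime} are proved in Sections~\ref{secql} and \ref{secex}.

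\section{Lipschitz symmetrizability is necessary for stable well posedness}\label{secnec}

\subsection{The main construction}

Let $X_\rho$ be the closed ball of radius $\rho$ centered at a point $\underline p$ of a euclidean space. Let $0<\ell\le1$ and $\beta\in\{0,1\}$, and let $M$ be a continuous $N\times N$ matrix on $X_{2\ell}$. A \emph{control} is a pair $(p(t),B(t))$, where $p$ is a Lipschitz path with $|\dot p|\le1$ and $B$ is a measurable matrix with $|B|\le\beta$. Its propagator is the solution of
\begin{equation}\label{ode}
\dot U=\big(M(p(t))+B(t)\big)U,\qquad U(0)=\Id .
\end{equation}

\begin{prop}\label{core}
Suppose that $\re\tr M=0$, and that there is $C_0\ge e$ such that $|U(t)|\le C_0$ on $[0,2\ell]$ for all controls with $p(0)=\underline p$ and $\dot p,B\in C_0^\infty(]0,2\ell[)$. Let $K=N\ell^{-1}\log C_0$. Then there is a hermitian matrix $S$ on $X_\ell$ such that $\tr S=1$ and
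\begin{equation}\label{coreest}
\Lip S\le CK,\qquad |SM+M^*S|\le CK,\qquad S\ge C^{-1}\max\{C_0^{-C},\beta K^{-2}\}\,\Id,
\end{equation}
where $C$ depends only on $N$.
\end{prop}

The point is that these bounds do not involve the size of $M$.

\begin{proof}
{\bf a)} Approximating $(\dot p,B)$ boundedly and almost everywhere, we see that $|U|\le C_0$ on $[0,2\ell]$ for all controls starting from $\underline p$. Any point of $X_\ell$ is reached from $\underline p$ in time $\ell$ with $B=0$. The corresponding propagator has a determinant of modulus one, so its inverse has norm at most $C_0^{N-1}$. By concatenation, $|U(t)|\le C_0^N=e^{K\ell}$ for $t\le\ell$ and all controls starting in $X_\ell$. From now on we only consider controls which stay in $X_\ell$. Iterating, they satisfy $|U(t)|\le C_0^Ne^{Kt}$ for all $t\ge0$.

{\bf b)} For $p\in X_\ell$ and $u\in\CC^N$, let
$$\mathcal N_p(u)=\sup e^{-Kt}|U(t)u|,$$
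the supremum being taken over $t\ge0$ and all controls starting from $p$. This is a norm, and $|u|\le\mathcal N_p(u)\le C_0^N|u|$. By concatenation, every control satisfies $\mathcal N_{p(t)}(U(t)u)\le e^{Kt}\mathcal N_{p(0)}(u)$. Therefore the dual balls
$$D_p=\{w\in\CC^N:\ |(u,w)|\le\mathcal N_p(u)\ \text{for all }u\}$$
satisfy $U(t)^*D_{p(t)}\subset e^{Kt}D_{p(0)}$. With $dw$ the Lebesgue measure on $\CC^N$, set
$$Q(p)=\int_{D_p}ww^*\,dw .$$
Since $D_p$ lies between the balls of radii $1$ and $C_0^N$, the extreme eigenvalues $q_-\le q_+$ of $Q(p)$ are positive and bounded, and $q_+/q_-\le C_0^{N(2N+2)}$. Changing variables, and using $|\det U(t)|\ge e^{-Nt}$ and $K\ge1$, we find
\begin{equation}\label{mono}
U(t)^*Q(p(t))U(t)=|\det U(t)|^{-2}\int_{U(t)^*D_{p(t)}}ww^*\,dw\le e^{K_1t}Q(p(0)),
\end{equation}
with $K_1=(4N+2)K$.

{\bf c)} Apply \eqref{mono} to a segment, run in both directions. As $U(t)=\Id+O(t)$, this shows that $Q$ is Lipschitz, with a constant which for the moment depends on $M$. At an interior point where $Q$ is differentiable, \eqref{mono} implies
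\begin{equation}\label{HJ}
\D_eQ+(QM+M^*Q)+(QB+B^*Q)\le K_1Q
\end{equation}
for all vectors $|e|\le1$ and all matrices $|B|\le\beta$. Take $e=0$ and $B=0$. The hermitian matrix $Q^{-1/2}(QM+M^*Q)Q^{-1/2}$ is at most $K_1\Id$, and its trace is $2\re\tr M=0$. Thus it is at least $-(N-1)K_1\Id$. We insert this in \eqref{HJ} and use that the signs of $e$ and $B$ are free:
$$\pm(QM+M^*Q)\le NK_1Q,\qquad\pm\D_eQ\le NK_1Q,\qquad\pm(QB+B^*Q)\le NK_1Q .$$
If $\beta=1$ and $q_+>q_-$, choose $B=r_+r_-^*$, where $r_\pm$ are unit eigenvectors associated with $q_\pm$. Then $\sqrt{q_+/q_-}$ is an eigenvalue of $Q^{-1/2}(QB+B^*Q)Q^{-1/2}$, so $q_+/q_-\le N^2K_1^2$. Hence $S=Q/\tr Q$ satisfies $|\D_eS|\le 2NK_1$ and the last two estimates of \eqref{coreest} almost everywhere. Since $S$ is Lipschitz and $X_\ell$ is convex, \eqref{coreest} follows.
\end{proof}

\begin{cor}\label{corcore}
Let $H$ be a continuous matrix with real trace on $X_{2\ell}$. Suppose that for all $\lambda>0$, $M=-i\lambda H$ satisfies the assumption of Proposition~$\ref{core}$ with $\beta=0$ and the same $C_0$. Then there is $S=S^*$ on $X_\ell$ such that $SH$ is hermitian, $c\,\Id\le S\le\Id$ and $\Lip S\le1/c$, where $c>0$ depends only on $N$, $\ell$ and $C_0$.
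\end{cor}

\begin{proof}
The matrices $S_\lambda$ given by the proposition are uniformly Lipschitz and uniformly positive, and $S_\lambda H-H^*S_\lambda=O(1/\lambda)$. By Ascoli's theorem they have a limit point as $\lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

The implication $i)\Rightarrow ii)$ is contained in Theorem~\ref{suf} below, and $ii)\Rightarrow iii)$ is trivial. For coefficients which depend only on $t$, let $U(t,\xi)$ solve
$$\dot U=-\big(iA(a(t),\xi)+B(t)\big)U,\qquad U(0)=\Id .$$

{\bf a)} Suppose that there is a symmetrizer which is Lipschitz in $a$. Differentiating $U^*S(a(t),\xi)U$ shows that $U$ and $U^{-1}$ are bounded for real $\xi$, which gives $iii)$. They are also entire functions of exponential type. By the Paley--Wiener theorem they are Fourier transforms of distributions supported in a fixed compact set, and this gives $iv)$.

{\bf b)} Conversely, assume $iii)$ and set $\beta=0$, or assume $iv)$ and set $\beta=1$. For each $C^1$ path $a$ and each continuous $B$ with $|B|\le\beta$, there is an integer $n$ such that
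\begin{equation}\label{petr}
|U(t,\xi)|\le n(1+|\xi|)^{\beta n},\qquad t\in[0,1],\ \xi\in\RR^d .
\end{equation}
In the first case this follows from Plancherel's theorem. In the second, the closed graph theorem bounds $\sup_t|u(t,0)|$ by a $C^\infty$ seminorm of $u_0$, and one applies this to plane waves. Taking $a$ constant and $B=0$ shows that the eigenvalues of $A(a,\xi)$ are real. So is its trace.

Fix $\underline a\in\Omega$ and $0<r<\operatorname{dist}(\underline a,\D\Omega)$. Consider the complete metric space of continuous pairs $(b,B)$ on $[0,1]$, vanishing at $t=0$, with $|b|\le r$ and $|B|\le\beta$, and put $a(t)=\underline a+\int_0^tb$. For each $n$, \eqref{petr} defines a closed subset. By Baire's theorem, one of these subsets has an interior point $(b_0,B_0)$. Moving this point slightly, we can assume that it vanishes on an interval $[0,2\tau]$, and that $|b_0|\le\theta r$ and $|B_0|\le\theta\beta$ for some $\theta<1$. Hence there is $\eps\in]0,1]$ such that \eqref{petr} holds on $[0,2\tau]$, with a fixed $n$, for all $(b,B)\in C_0^\infty(]0,2\tau[)$ with $|b|\le\eps$ and $|B|\le\eps\beta$.

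Taking $\eps t$ as time variable, we see that Proposition~\ref{core} applies with
$$\underline p=\underline a,\qquad\ell=\eps\tau,\qquad M=-i\lambda A(\cdot,\omega),\qquad C_0=en(1+\lambda)^{\beta n},$$
for all $\lambda>0$ and $|\omega|=1$. If $\beta=0$, Corollary~\ref{corcore} provides a symmetrizer $S(\cdot,\omega)$ on $X_\ell$, with bounds independent of $\omega$. If $\beta=1$, we have $K=O(\log\lambda)$, and we obtain for large $\lambda$ hermitian matrices $S$ on $X_\ell$ such that
\begin{equation}\label{approx}
\frac{\Id}{C\log^2\lambda}\le S\le\Id,\qquad\Lip S\le C\log\lambda,\qquad|SA(\cdot,\omega)-A(\cdot,\omega)^*S|\le\lambda^{-1/2}.
\end{equation}
When the $A_j$ are analytic, Proposition~\ref{propapp} of the appendix converts these approximate symmetrizers into an exact one. In both cases, there is a symmetrizer near $\underline a$ which is Lipschitz in $a$.

{\bf c)} Suppose finally that the family is isotropic and that $S$ is Lipschitz in $a$. For $\xi\in S^{d-1}$ near a given point $\omega$, choose $R_\xi\in SO(d)$, smooth in $\xi$, with $R_\xi\omega=\xi$. By \eqref{iso},
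$$P(R_\xi,a)^*\,S\big(\sigma(R_\xi,a),\omega\big)\,P(R_\xi,a)$$
symmetrizes $A(a,\xi)$, and it is locally Lipschitz in $(a,\xi)$. This proves $i)$. \qed

\subsection{Proof of Theorem~\ref{conv}}

The sufficiency of a Lipschitz symmetrizer is again contained in Theorem~\ref{suf}. We prove the converse by using $v$ to steer a wave packet in phase space. Let $L_v=\D_t+v\cdot\nabla_x+A(x,\D_x)$.

{\bf a)} The set of $v\in\mathcal V$ such that $L_v$ satisfies \eqref{est} with $C=n$, for all compactly supported $u\in C^1([0,1]\times\RR^d)$, is closed. By Baire's theorem, for some $n$ it contains a set $\{\|v-v_0\|_{L^1C^k_b}\le2\eps\}$. Choose $\tau>0$ such that the norm of $v_0$ in $L^1([0,\tau];C^k_b)$ is at most $\eps$. Then \eqref{est} holds on $[0,\tau]$ with $C=n$ as soon as $\|v\|_{L^1([0,\tau];C^k_b)}\le\eps$, as one sees by extending $v$ by $v_0$ for $t>\tau$.

{\bf b)} Let $\underline p=(\underline x,\underline\xi)$ with $|\underline\xi|=1$, and let $\ell\le1/4$. Let $p(s)=(x(s),\xi(s))$, $0\le s\le2\ell$, be a smooth path starting from $\underline p$ with $|\dot p|\le1$. With $\chi\in C_0^\infty(\RR^d)$ equal to $1$ near $0$, set
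$$V(s,x)=\chi(x-x(s))\Big(\dot x(s)+G(s)\big(x-x(s)\big)\Big),\qquad G=-\frac{\xi\,\dot\xi^{\,T}}{|\xi|^2}.$$
Then $|G|\le2$. We fix $\ell$, independently of $\underline p$ and of the path, so that $\|V\|_{L^1C_b^k}\le\eps$. Let $\lambda>0$, and let $\phi$ and $w$ solve
$$\D_s\phi+V\cdot\nabla\phi=0,\qquad\D_sw+V\cdot\nabla w+i\lambda A(x,\nabla\phi)w=0,$$
with $\phi(0,x)=x\cdot\underline\xi$ and $w(0,\cdot)\in C_0^\infty$. The curve $x(s)$ is an integral curve of $V$, and $\nabla\phi(s,x(s))=\xi(s)$ because $\dot\xi=-G^T\xi$. For small $\delta>0$ and $t\le2\ell\delta$, put
$$v(t,x)=\delta^{-1}V(t/\delta,x),\qquad u(t,x)=e^{i\lambda\phi(t/\delta,x)/\delta}\,w(t/\delta,x).$$
Then $|L_vu|=|A(x,\D_x)w|$, so $L_vu=O(\delta)$ in $L^1([0,2\ell\delta];L^2)$. Using a) and letting $\delta\to0$, we get $\|w(s)\|_{L^2}\le n\|w(0)\|_{L^2}$.

Now let $w(0,\cdot)$ concentrate at $\underline x$. The Jacobian of the flow of $V$ at this point is $\exp\int_0^s\tr G\ge e^{-1}$. Hence the propagator of $-i\lambda A(p(s))$ is bounded by $en$.

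{\bf c)} Constant paths show that the eigenvalues of $A(x,\xi)$ are real. Corollary~\ref{corcore} then gives a symmetrizer on the ball of radius $\ell$ centered at $\underline p$, with bounds independent of $\underline p$. It remains to restrict these symmetrizers to $|\xi|=1$ and glue them by a uniform partition of unity. \qed

\section{Lipschitz symmetrizability is sufficient for $C^{1,\alpha}$ coefficients}\label{secsuf}

In this section $\mathbf A=A(t,x,\D_x)+v(t,x)\cdot\nabla_x$, where $v$ is a real vector field, and $B(t)$ is a strongly measurable family of bounded operators on $L^2$.

\begin{theo}\label{suf}
Let $S(t,x,\xi)$ be a symmetrizer of $A(t,x,\xi)$ with $c\,\Id\le S\le c^{-1}\Id$. Suppose that for $t\in[0,T]$
$$\|A_j(t)\|_{C^{1,\alpha}}+\Lip_{\RR^d\times S^{d-1}}S(t)\le R,\qquad\|\D_tA_j(t)\|_{L^\infty}+\|\D_tS(t)\|_{L^\infty}\le m(t),$$
and that $\Gamma(t)=1+m(t)+\|v(t)\|_{C^{1,\alpha}}+\|B(t)\|$ is integrable. Then for all $u_0\in L^2$ and $f\in L^1L^2$, the Cauchy problem for $\D_t+\mathbf A+B$ has a unique solution in $L^\infty L^2$. It belongs to $C^0L^2$ and
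\begin{equation}\label{sufest}
\|u(t)\|_{L^2}\le C_1\exp\Big(\gamma\int_0^t\Gamma\Big)\Big(\|u_0\|_{L^2}+\int_0^t\|f\|_{L^2}\Big),
\end{equation}
where $C_1$ depends only on $(d,N,c)$, and $\gamma$ only on $(d,N,c,\alpha,R)$.
\end{theo}

We work at frequencies of size $1/h$, $0<h\le1$, and write $r=\sqrt h$. A standard mollification of $S$ at scale $r$ would destroy the symmetry of $SA$ by more than the admissible error $O(h)$. Instead, we use a regularization which reproduces the coefficients exactly.

\subsection{Commutators and symbols of finite rank}

\begin{lem}\label{lemcom}
If $f$ is a bounded Lipschitz matrix on $\RR^d$ and $g\in C^{1,\alpha}$ is scalar, then $\|[f(D),g]\|\le C\Lip f\,\|g\|_{C^{1,\alpha}}$.
\end{lem}

\begin{proof}
Write $g=\sum_{k\ge0}g_k$, where the spectrum of $g_k$ is contained in $\{|\xi|\le2^{k+1}\}$ and $\|g_k\|_{L^\infty}\le C2^{-k(1+\alpha)}\|g\|_{C^{1,\alpha}}$. For fixed $k$, let $E_\nu$ be the Fourier projectors on the cubes of a grid of side $2^k$, with centers $\xi_\nu$. The block
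$$E_{\nu'}[f(D),g_k]E_\nu=E_{\nu'}[f(D)-f(\xi_\nu),g_k]E_\nu$$
vanishes unless $|\xi_{\nu'}-\xi_\nu|\le C2^k$, and then its norm is at most $C2^k\Lip f\,\|g_k\|_{L^\infty}$. The operator $[f(D),g_k]$ therefore satisfies a bound of the same form, and we sum over $k$.
\end{proof}

We say that a bounded matrix symbol $q(x,\xi)$ has \emph{rank at most $n$} if the Fourier transform of $q(x,\cdot)$ is supported in the ball of radius $1/r$, and if for each cube $Q\subset\RR^d$ of side $r$, the entries of the $q(\cdot,\xi)$, $\xi\in\RR^d$, span a subspace of $L^\infty(Q)$ of dimension at most $n$.

\begin{lem}\label{lemrank}
For such a symbol and a scalar $g\in C^{1,\alpha}$,
$$\|q(x,hD)\|\le C_n\|q\|_{L^\infty},\qquad\|[q(x,hD),g]\|\le C_nh\|\nabla_\xi q\|_{L^\infty}\|g\|_{C^{1,\alpha}} .$$
\end{lem}

\begin{proof}
By Auerbach's lemma, the subspace associated with $Q$ has a basis $e_i$ such that the $e_i$ and the dual forms all have norm one. Thus on $Q$ we have $q=\sum_{i\le n}e_i(x)q_i(\xi)$, where the $q_i$ inherit the bounds and the spectral condition of $q$. The kernel of $q_i(hD)$ is supported in $\{|x-y|\le h/r=r\}$. Hence
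$$1_Q\,q(x,hD)=\sum_i1_Q\,e_i\,q_i(hD)\,1_{3Q},$$
and there is the same formula for the commutators with $g$. Use Lemma~\ref{lemcom} for the latter, and sum the squares of the $L^2$ norms over a grid of cubes.
\end{proof}

\subsection{Regularization of the symmetrizer}

Let $\mu(t)=t+\int_0^tm$. The $A_j$ and $S$ are Lipschitz functions of $z=(\mu,x)$, which we extend to $\RR^{1+d}$ so as to be independent of $\mu$ on each side of $[0,\mu(T)]$. Below, $C$ denotes constants which depend only on $(d,N,c,\alpha,R)$.

Choose a real $\phi\in C_0^\infty(]-1,1[^{1+d})$ with $\sum_{\nu\in\ZZ^{1+d}}\phi(z-\nu)^2=1$. Let $\phi_\nu(z)=\phi(z/r-\nu)$, which is supported in the cube $Q_\nu$ of side $2r$ and center $z_\nu=r\nu$. Equip the real Lipschitz functions on $Q_\nu$ with the norm
$$\|f\|_\nu=\max\{r^{-1}\|f\|_{L^\infty},\Lip f\}.$$
The function $1$ and the real and imaginary parts of the entries of the $A_j$ span a subspace of dimension at most $n_0=1+2dN^2$. By Auerbach's lemma and the Hahn--Banach theorem, there is a projector $P_\nu$ onto it of norm at most $n_0$. We extend $P_\nu$ linearly to complex functions and entrywise to matrices, so that it commutes with taking adjoints, and set
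$$Pf=\sum_\nu\phi_\nu^2\,P_\nu f .$$

\begin{lem}\label{lemP}
For Lipschitz $f$, one has $|P_\nu f-f(z_\nu)|\le Cr\Lip f$ on $Q_\nu$, and
\begin{equation}\label{P1}
|Pf-f|\le Cr\Lip f,\qquad\Lip Pf\le C\Lip f,
\end{equation}
\begin{equation}\label{P2}
|P(fA_j)-(Pf)A_j|\le Cr^2\Lip f .
\end{equation}
\end{lem}

\begin{proof}
Let $f'=f-f(z_\nu)$ and $A_j'=A_j-A_j(z_\nu)$. Then $\|f'\|_\nu\le C\Lip f$ and $P_\nu f=f(z_\nu)+P_\nu f'$. This proves the first assertion and the bound $\|P_\nu f-f\|_\nu\le C\Lip f$, from which \eqref{P1} follows. Since $P_\nu$ fixes the constants and $A_j'$,
$$P_\nu(fA_j)-(P_\nu f)A_j=P_\nu(f'A_j')-(P_\nu f')A_j' .$$
As $\|f'A_j'\|_\nu\le Cr\Lip f$, both terms are bounded by $Cr^2\Lip f$.
\end{proof}

Let $J$ be the convolution in $\xi$ with $r^{-d}\rho(\xi/r)$, where $\rho\ge0$ is an even Schwartz function of integral one whose Fourier transform is supported in the unit ball. Let $\psi\in C_0^\infty(\RR^d\setminus\{0\})$ satisfy $0\le\psi\le1$ and $\psi=1$ on $\{1/2\le|\xi|\le2\}$. Then $S^\flat=\psi S$ is Lipschitz in $(z,\xi)$. Define the hermitian symbol $\widetilde S$ and the operator $\Sigma_h$ by
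$$\widetilde S=PJS^\flat,\qquad\Sigma_h(t)=\widetilde S(\mu(t),x,hD).$$

\begin{lem}\label{lemsymb}
One has $|\widetilde S-S^\flat|\le Cr$, $|\nabla_{z,\xi}\widetilde S|\le C$ and $|\widetilde SA-A^*\widetilde S|\le Ch$.
\end{lem}

\begin{proof}
The bounds on $\widetilde S-S^\flat$ and $\nabla_z\widetilde S$ follow from \eqref{P1}. The same inequality shows that
\begin{equation}\label{P3}
|PF|\le\|F\|_{L^\infty}+Cr\Lip_zF .
\end{equation}
The function $F=\nabla_\xi JS^\flat$ is bounded and $\Lip_zF\le C/r$, so $\nabla_\xi\widetilde S$ is bounded. Next consider
$$F=\xi_jJS^\flat-J(\xi_jS^\flat)=r\int\eta_j\rho(\eta)S^\flat(z,\xi-r\eta)\,d\eta .$$
We have $\Lip_zF\le Cr$, and $|F|\le Cr^2$ because $\rho$ is even. By \eqref{P3} and then \eqref{P2},
$$\widetilde SA=\sum_j\big(PJ(\xi_jS^\flat)\big)A_j+O(h)=PJ(S^\flat A)+O(h),$$
and $PJ(S^\flat A)$ is hermitian.
\end{proof}

\begin{prop}\label{propop}
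There are $C_1(d,N,c)$ and $h_0(d,N,c,\alpha,R)>0$ such that for $h\le h_0$ and all $w\in L^2$ with spectrum in $\{1/2\le h|\xi|\le2\}$,
\begin{gather}
\|\Sigma_h\|\le C_1,\qquad\|\Sigma_h(t)-\Sigma_h(t')\|\le C|\mu(t)-\mu(t')|,\label{op1}\\
\re(\Sigma_hw,w)\ge\frac c2\|w\|^2,\label{op2}\\
\|(\Sigma_h\mathbf A+\mathbf A^*\Sigma_h)w\|\le C\big(1+\|v(t)\|_{C^{1,\alpha}}\big)\|w\|.\label{op3}
\end{gather}
\end{prop}

\begin{proof}
On each cube, $\widetilde S$ is a sum of a bounded number of products $e(z)q(\xi)$, where $q$ has its spectrum in the ball of radius $1/r$. Hence all the symbols which occur below have rank at most $n(d,N)$, and \eqref{op1} follows from Lemmas~\ref{lemrank} and \ref{lemsymb}.

The matrices $f_\nu=JS^\flat(z_\nu,\cdot)-cJ\psi\,\Id$ are nonnegative and uniformly Lipschitz. By Lemmas~\ref{lemP} and \ref{lemrank},
$$\Sigma_h=c\,(J\psi)(hD)+\sum_\nu\phi_\nu^2f_\nu(hD)+O(r).$$
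After a dilation, Lemma~\ref{lemcom} gives $[f_\nu(hD),\phi_\nu]=O(h/r)=O(r)$. The kernels of these commutators are supported in $\{|x-y|\le r\}$, and the supports of the $\phi_\nu$ have bounded overlap. Thus the sum above equals $\sum\phi_\nu f_\nu(hD)\phi_\nu\ge0$ up to $O(r)$. Since $J\psi=\psi+O(r)$, \eqref{op2} follows.

Finally, we commute the entries of $A_j$ with $\Sigma_h$ by Lemma~\ref{lemrank}, and use $\|\D_jw\|\le2\|w\|/h$:
$$\Sigma_hA_j\D_jw=(\widetilde SA_j)(x,hD)\D_jw+O(\|w\|).$$
Since $\nabla_x\widetilde S$ is bounded,
$$\D_j(A_j^*\Sigma_hw)=(A_j^*\widetilde S)(x,hD)\D_jw+O(\|w\|).$$
So the contribution of $A$ to \eqref{op3} is $ih^{-1}(\widetilde SA-A^*\widetilde S)(x,hD)w+O(\|w\|)$, which is $O(\|w\|)$. The same computation applies with $v_j\Id$ in place of $A_j$, and there the two principal terms cancel exactly.
\end{proof}

\subsection{Proof of Theorem~\ref{suf}}

Let $\Id=\sum_{k\ge0}\Theta_k$ be a Littlewood--Paley decomposition, where for $k\ge1$ the symbol of $\Theta_k$ is supported in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. We use the classical estimate (see \cite[Lemma 2.7]{M})
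\begin{equation}\label{LP}
\sum_k\|[g\D_j,\Theta_k]u\|_{L^2}^2\le C\|g\|_{W^{1,\infty}}^2\|u\|_{L^2}^2 .
\end{equation}
If $u\in L^\infty L^2$ is a solution, then $u_k=\Theta_ku$ is absolutely continuous with values in $L^2$, and
$$\D_tu_k+\mathbf Au_k=g_k:=\Theta_k(f-Bu)+[\mathbf A,\Theta_k]u .$$
Let $e_k=\re(\Sigma_{2^{-k}}u_k,u_k)$ if $2^{-k}\le h_0$, and $e_k=\|u_k\|^2$ for the remaining $k$; we can assume $h_0<1$. By Proposition~\ref{propop}, $e_k\approx\|u_k\|^2$ with constants depending only on $(d,N,c)$, and, taking $C_1\ge1$,
$$|e_k'|\le C\,\Gamma\,\|u_k\|^2+2C_1\|u_k\|\,\|g_k\| .$$
Summing over $k$, and using \eqref{LP} and Gronwall's lemma, we obtain \eqref{sufest}, and thus uniqueness. We also obtain $\sum_k\sup_te_k<\infty$, so that $u\in C^0L^2$.

The adjoint problem, backward in time, satisfies assumptions of the same form, with symmetrizer $S^{-1}$. Its energy estimate gives the existence of a solution in $L^\infty L^2$ by the usual duality argument. \qed

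\section{Quasilinear systems}\label{secql}

We prove Theorem~\ref{thql}. By step c) in the proof of Theorem~\ref{main}, it suffices to prove the two assertions about arbitrary systems.

\subsection{Necessity}

Fix $\underline u\in\Omega$. By continuity at the data $(\underline u,0)$ and uniqueness, there are $\eps\in]0,1]$ and $T>0$ such that every solution on an interval $[0,T']\subset[0,T]$ satisfies
\begin{equation}\label{noinfl}
\|u(0)-\underline u\|_{H^s}+\|f\|_{L^1H^s}\le\eps\quad\Longrightarrow\quad\|u(t)-\underline u\|_{H^s}\le1 .
\end{equation}
Choose real $\chi,\chi_1\in C_0^\infty(\RR^d)$ with $\|\chi\|_{L^2}^2=2$, $0\le\chi_1\le1$, and $\chi_1=1$ near the support of $\chi$. Choose $\ell\le1$ such that $2\ell\|\chi_1\|_{H^s}\le\eps/3$ and the closed ball of radius $2\ell$ centered at $\underline u$ lies in $\Omega$.

Let $p$ be a smooth path on $[0,2\ell]$ starting from $\underline u$, with $|\dot p|\le1$. Let $\xi\ne0$, and let $w$ solve $\dot w=-iA(p,\xi)w$ with $|\xi|^s|w(0)|=\eps/3$. For small $\delta>0$ and $t\le2\ell\delta$, set
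$$u=\underline u+\chi_1(x)\big(p(t/\delta)-\underline u\big)+z,\qquad z=\delta^s\chi(x)\re\big(e^{ix\cdot\xi/\delta}w(t/\delta)\big).$$
This is an exact solution of \eqref{ql} with
\begin{align*}
f={}&\delta^{-1}\chi_1\dot p+A(u,\nabla\chi_1)(p-\underline u)+\delta^s\re\big(e^{ix\cdot\xi/\delta}A(p,\nabla\chi)w\big)\\
&+\sum_j\big(A_j(p+z)-A_j(p)\big)\D_jz .
\end{align*}
The second term is bounded in $H^s$ as $\delta\to0$, since $z=0$ on the support of $\nabla\chi_1$. So is the third. The $H^s$ norm of the last is at most
$$C\big(\|z\|_{L^\infty}\|z\|_{H^{s+1}}+\|z\|_{H^s}\|\nabla z\|_{L^\infty}\big)=O(\delta^{s-1}).$$
Hence $\|f\|_{L^1H^s}\le\eps/3+O(\delta)$. Moreover $\|z(\delta\tau)\|_{H^s}\to|\xi|^s|w(\tau)|$ for each $\tau\in[0,2\ell]$. Thus \eqref{noinfl} applies for small $\delta$, and gives $|\xi|^s|w(\tau)|\le2$, that is $|w(\tau)|\le6\eps^{-1}|w(0)|$.

This bound is independent of $\xi$ and of the path. Corollary~\ref{corcore}, applied to the real matrices $A(\cdot,\omega)$, gives a symmetrizer near $\underline u$ which is Lipschitz in $u$. \qed

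\subsection{Sufficiency}

With Theorem~\ref{suf} at hand, we can follow Kato's scheme \cite{Ka}. Let $\Lambda=(1-\Delta)^{1/2}$. The equation $L_au=f$ is equivalent, for $w=\Lambda^s(u-\underline u)$, to
\begin{equation}\label{eqw}
L_aw=\mathcal B(a)w+\Lambda^sf,\qquad\mathcal B(a)=[A(a,\D_x),\Lambda^s]\Lambda^{-s}.
\end{equation}
Since $s>d/2+1$, one has $\|[g,\Lambda^s]\D_ju\|_{L^2}\le C\|g\|_{H^s}\|u\|_{H^s}$ (\cite{KP}). So $\mathcal B(a)$ is bounded on $L^2$, and is a Lipschitz function of $a$, when $a-\underline u$ is bounded in $H^s$ and $a$ takes its values in a fixed compact set. Also $H^s\subset C^{1,\alpha}$ for some $\alpha>0$.

Fix a compact neighborhood $\mathcal K\subset\Omega$ of the closure of the range of $u_0$. It determines $c$, and thus the constant $C_1\ge1$ in \eqref{sufest}. Fix $R_0>2C_1(\|u_0-\underline u\|_{H^s}+\|f\|_{L^1H^s})$. Let $\mathcal Y$ be the set of $a\in\underline u+C^0([0,T];H^s)$ such that
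$$a(0)=u_0,\qquad\|a(t)-\underline u\|_{H^s}\le R_0,\qquad\|\D_ta\|_{L^1L^\infty}\le\delta .$$
If $\delta$ and $T$ are small, these fields take their values in $\mathcal K$, and Theorem~\ref{suf} applies to \eqref{eqw} with an exponential factor at most $2$. The solution of $L_au=f$, $u(0)=u_0$, then satisfies $\|u(t)-\underline u\|_{H^s}\le R_0$ and
$$\|\D_tu\|_{L^1L^\infty}\le C(R_0)T+C\|f\|_{L^1([0,T];H^s)},$$
which is less than $\delta$ after decreasing $T$. These choices can be made uniformly for nearby data. Thus $a\mapsto u$ preserves $\mathcal Y$, and for small $T$ it is a contraction for the norm of $C^0L^2$. The iterates converge to a solution $u\in\underline u+L^\infty H^s$ of \eqref{ql}. Theorem~\ref{suf}, applied to \eqref{eqw} with $a=u$, shows that it is continuous with values in $H^s$.

The difference of two solutions $u,u'$ satisfies an equation $(L_u+B)(u-u')=f-f'$ with $B\in L^\infty$. This gives uniqueness, and shows that $u_n\to u$ in $C^0L^2$ when the data converge. The evolution operators $U_n(t,t')$ of $L_{u_n}$ are uniformly bounded on $L^2$ and on $H^s$. If $U$ is that of $L_u$, then
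$$\|(U_n-U)(t,t')g\|_{L^2}\le C\|u_n-u\|_{C^0L^2}\|g\|_{H^s}.$$
By density, $U_n\to U$ strongly on $L^2$, uniformly in $(t,t')$. Duhamel's formula for \eqref{eqw} now yields
$$\|(w_n-w)(t)\|_{L^2}\le o(1)+C\int_0^t\|w_n-w\|_{L^2},$$
and therefore $u_n\to u$ in $C^0H^s$. \qed

\section{Examples and counterexamples}\label{secex}

\subsection{Systems on both sides of the threshold}

Consider a $3\times3$ matrix $H=\left(\begin{smallmatrix}H_0&b\\0&0\end{smallmatrix}\right)$, with $H_0$ a symmetric invertible $2\times2$ block. If $S$ is a symmetrizer, then $S_{11}$ commutes with $H_0$ and $H_0S_{12}=S_{11}b$. Hence $S_{11}^{-1}S_{12}=q:=H_0^{-1}b$. Conversely, if $H_0q=b$ and $P=\left(\begin{smallmatrix}\Id&q\\0&1\end{smallmatrix}\right)$, then $P^*P$ is a symmetrizer. So the best regularity of a symmetrizer is that of $q$.

\medbreak\noindent{\bf Example 1.} For the quasilinear system
$$\D_tu+\begin{pmatrix}u_1&u_2^2&u_2^k\\u_2^2&-u_1&0\\0&0&0\end{pmatrix}\D_xu=f,\qquad\text{one has}\quad q=\frac{u_2^k}{u_1^2+u_2^4}\begin{pmatrix}u_1\\u_2^2\end{pmatrix}.$$
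When $k=3$, $q$ is continuous. It is not Lipschitz, since $q_2=u_2$ for $u_1=0$ and $q_2=u_2/2$ for $u_1=u_2^2$. This system has a continuous symmetrizer and is ill posed in every $H^s$, $s>3/2$. When $k=4$, $q$ is Lipschitz but not $C^1$, and the system is well posed in all these spaces.

\medbreak\noindent{\bf Example 2.} In dimension $d=3$, take constant coefficients, with $H_0=\left(\begin{smallmatrix}\xi_1&\xi_2\\\xi_2&-\xi_1\end{smallmatrix}\right)$ and $b=(\xi_2,0)$. Then $q$ is bounded, but discontinuous at $\xi=(0,0,1)$. The system is well posed in $L^2$, so isotropy cannot be omitted in the implication $ii)\Rightarrow i)$ of Theorem~\ref{main}. By Theorem~\ref{conv}, some convection term makes it ill posed.

\subsection{Well posedness depends on the direction of time}

We prove Theorem~\ref{thtime}. Let $\chi\in C_0^\infty(]-1,1[)$ be real, even and equal to $1$ near $0$. For $t\ne0$ define the even functions
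$$g=e^{-1/|t|},\qquad b=\chi(t)\sin\log|t|,\qquad\theta=\arcsin\big(\tfrac12\cos\log|t|\big),$$
and the column vectors $n=(\cos\theta,\sin\theta)$, $k=(-\sin\theta,\cos\theta)$, $e_1=(1,0)$. With $A_1=\operatorname{diag}(0,1)$, consider the following system for $(u,w)\in\CC^2\times\CC$:
\begin{equation}\label{sys}
\D_tu+A_1\D_xu+g\,nn^T\D_y(u-bwe_1)=0,\qquad\D_tw=0 .
\end{equation}
Since $g$ is flat at $0$, the coefficients are smooth, with bounded derivatives. The system is block triangular with symmetric diagonal blocks, and the directions $dt+\eps\,dx$, $|\eps|<1$, lie in its cone of hyperbolicity.

We will see that $u$ is amplified by a factor $\log(1/|t\xi|)$ when $|t\xi|$ is small, and that this amplification is undone after $t=0$. It is felt on the hyperplane $t=0$, but it is square integrable on the tilted ones.

Let $(\xi,\eta)$ be the variables dual to $(x,y)$. For $\hat w=1$, the equation for $\hat u$ is $\mathcal R\hat u=0$, where
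$$\mathcal Rm=m'+i\xi A_1m+i\eta g\,nn^T(m-be_1).$$
For large $|\eta|$, define $\sigma\in]0,1/e]$ by $|\eta|\sigma^{3/2}g(\sigma)=1$, and let $l=\log(1/\sigma)$. Then $\sigma\to0$ as $|\eta|\to\infty$, and $l\sigma^{1/2}$ is bounded. Let $\Phi(z)=\log(1+1/z)$. In what follows, constants are independent of $\xi$ and $\eta$.

\begin{lem}\label{lemzeta}
Let $\zeta(t,\xi)$ be the solution for $t\ne0$ of
\begin{equation}\label{eqzeta}
\zeta'+i\xi\cos^2\theta\;\zeta=\kappa:=b'\sin\theta,\qquad\zeta=0\ \text{ for }|t|\ge1 .
\end{equation}
Then $\zeta(-t)=\overline{\zeta(t)}$, and for $0<|t|\le1$,
$$|\zeta|\le C\min\Big\{\log\frac1{|t|},\Phi(|t\xi|)\Big\},\quad|\zeta'|+|\xi\zeta|\le\frac C{|t|},\quad|\xi\zeta'|\le\frac C{t^2},\quad|\im\zeta|\le C .$$
Moreover, $|\zeta(t,0)|\to\infty$ as $t\to0$.
\end{lem}

\begin{proof}
The symmetry holds because $\kappa$ is odd and real. Let $t>0$ and $\varpi=\cos^2\theta\in[3/4,1]$. We have $\kappa^{(j)}=O(t^{-1-j})$, $\varpi^{(j)}=O(t^{-j})$ and
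$$\zeta(t)=-\int_t^1\exp\Big(i\xi\int_t^s\varpi\Big)\kappa(s)\,ds .$$
This gives $|\zeta|\le C\log(1/t)$ and, integrating by parts, $|\xi\zeta|\le C/t$. By the equation, $|\zeta'|\le C/t$. When $t|\xi|\le1$, we integrate the equation from $1/|\xi|$ to $t$ and get $|\zeta|\le C+C\log(1/|t\xi|)$. Thus $|\zeta|\le C\Phi(|t\xi|)$ in all cases.

The function $\zeta'/\varpi$ satisfies \eqref{eqzeta} with right-hand side $(\kappa/\varpi)'$, and the same integration by parts gives $|\xi\zeta'|\le C/t^2$. Next, $(\im\zeta)'=-\xi\varpi\re\zeta$. So for $t|\xi|\le1$, $\xi\ne0$,
$$|\im\zeta(t)|\le C+C\int_0^{1/|\xi|}|\xi|\,\Phi(s|\xi|)\,ds\le C .$$
For $t|\xi|\ge1$, $\zeta$ itself is bounded, and for $\xi=0$ it is real. Finally, $\kappa=\cos^2(\log t)/2t$ for small $t$, and its integral diverges at $0$.
\end{proof}

\begin{lem}\label{lemm}
For large $|\eta|$ there is a function $m(t,\xi)$ of the form
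$$m=be_1+\zeta k+qe_1\quad(|t|>\sigma),\qquad m=\zeta(\sigma,\xi)k(\sigma)\quad(|t|<\sigma),$$
where $q=0$ for $|t|\ge1$ and $\int_{|t|>\sigma}\sup_\xi|q'|\,dt\le C$, such that $|\mathcal Rm|\le\nu$. Here $\nu$ is a positive measure on $[-1,1]$, independent of $\xi$, of mass at most $C$.
\end{lem}

\begin{proof}
We use $k'=-\theta'n$, $e_1=\cos\theta\,n-\sin\theta\,k$ and $A_1k=\cos\theta\,(\sin\theta\,n+\cos\theta\,k)$. By \eqref{eqzeta},
$$\mathcal R(be_1+\zeta k)=\rho\,n,\qquad\rho=b'\cos\theta-\theta'\zeta+i\xi\zeta\sin\theta\cos\theta .$$
Take $q=i\rho/(\eta g\cos\theta)$. Since $A_1e_1=0$, we get $\mathcal Rm=q'e_1$ for $|t|>\sigma$. There, Lemma~\ref{lemzeta} gives $|\rho|\le Cl/|t|$ and $|\rho'|\le Cl/t^2$. Therefore
$$|q'|\le\frac{Cl}{|\eta|}\Big|\Big(\frac1{tg}\Big)'\Big|,\qquad\int_{|t|>\sigma}\sup_\xi|q'|\,dt\le\frac{Cl}{|\eta|\sigma g(\sigma)}=Cl\sigma^{1/2}\le C .$$
In particular $q$ is bounded.

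For $|t|<\sigma$ we have $|\mathcal Rm|\le C/\sigma+Cl|\eta|g$. Since $g=t^2g'$ for $t>0$, the integral of this bound is at most $C+Cl|\eta|\sigma^2g(\sigma)\le C$.

It remains to consider the Dirac masses at $t=\pm\sigma$. The jumps of $m$ are bounded, because $b$ and $q$ are bounded, $k$ is even, and $|\zeta(\sigma)-\zeta(-\sigma)|=2|\im\zeta(\sigma)|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thtime}$]
We call \emph{free} the solutions of \eqref{sys} with $w=0$. They solve a symmetric system, whose evolution is unitary for each $(\xi,\eta)$.

{\bf a)} By Lemma~\ref{lemm} and Duhamel's formula, there is an exact solution $\hat u=m+O(1)$ of $\mathcal R\hat u=0$. Take $\xi=0$ and let $\eta\to\infty$. Then $|\hat u(0)|\to\infty$, while $\hat u(T)$ stays bounded for each fixed $T>0$. Subtract the free solution which equals $\hat u(0)$ at $t=0$. We obtain a solution with data $(\hat u,\hat w)=(0,1)$ whose norm at time $T$ tends to infinity. The solution operator is a Fourier multiplier which is continuous in $(\xi,\eta)$, so it is unbounded on $L^2$. This proves $ii)$.

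{\bf b)} Fix $0<|\eps|<1$. For each $\eta$, \eqref{sys} is a system in $(t,x)$ with constant symmetric principal part, so it is well posed for the time variable $t+\eps x$. By Plancherel's theorem in $y$ and Duhamel's formula, it suffices to bound its evolution operator between any two lines $\Delta_\tau=\{t+\eps x=\tau\}$, uniformly in $\eta$. We parametrize these lines by $x$. Free solutions satisfy $\D_t|u|^2+\D_x(A_1u,u)=0$. As $\Id+\eps A_1$ is positive definite, their $L^2$ norms on all the lines $\Delta_\tau$ and $\{t=s\}$ are equivalent, uniformly in $\eta$.

It is therefore enough to find, for each Schwartz function $w(x)$, one solution $u$ such that
\begin{equation}\label{trace}
\sup_\tau\|u\|_{L^2(\Delta_\tau)}\le C\|w\|_{L^2} .
\end{equation}
Let $W(t,s)$ be the free evolution. Write $\mathcal Rm=r(t,\xi)\,\nu$ with $|r|\le1$, and take
$$u(t)=m(t,D_x)w-\int_{s<t}W(t,s)\,r(s,D_x)w\;\nu(ds).$$
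For bounded $\eta$ we use the same formula with $m=0$ and $\nu=|\eta gb|\,dt$. The integral satisfies \eqref{trace} by Minkowski's inequality.

We examine the terms of $m(t,D_x)w$. The one containing $b$ is bounded pointwise by $C|w(x)|$. The one containing $q$ is bounded pointwise by $\int_{|s|>\sigma}|q'(s,D_x)w(x)|\,ds$, whose norm in $L^2(dx)$ is at most $C\|w\|_{L^2}$. Since $\Phi$ decreases, the rest of $m$ is bounded by $C\Phi(|t\xi|)$ for all $t$. Its contribution is therefore bounded by $CF(t)$, where
$$F(t)=\int\Phi(|t\xi|)\,|\hat w(\xi)|\,d\xi=\int\Phi(|z|)\,\frac{|\hat w(z/t)|}{|t|}\,dz .$$
By Minkowski's inequality,
$$\|F\|_{L^2(dt)}\le\|\hat w\|_{L^2}\int\Phi(|z|)\,|z|^{-1/2}dz\le C\|w\|_{L^2}.$$
On $\Delta_\tau$ one has $|dx|=|dt|/|\eps|$, and \eqref{trace} follows. This proves $i)$.
\end{proof}

\section{Appendix: Approximate symmetrizers of analytic matrices}

We use two known results. The first is the finiteness principle of Fefferman and Shvartsman \cite[Theorem 1.1]{FS}. Let $F$ map a metric space to the nonempty compact convex subsets of $\RR^k$. If its restriction to every set of at most $2^k$ points has a selection with Lipschitz constant at most $K$, then $F$ has a selection with Lipschitz constant at most $\gamma(k)K$.

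The second is due to van den Dries \cite{vdD}. Consider the sets defined by first order formulas in polynomials and in restrictions of analytic functions to compact cubes. If a positive function $\kappa(\eps)$ has such a graph, then $\kappa(\eps)\sim c\,\eps^{-\rho}$ as $\eps\to0^+$, for some $c>0$ and some rational $\rho$.

Let $X\subset\Omega$ be a closed ball and let $n=2^{N^2}$. We say that $\mathcal P(K,\eps)$ holds if, for all $\omega\in S^{d-1}$ and all $a_1,\dots,a_n\in X$, there are hermitian matrices $S_1,\dots,S_n$ such that
$$K^{-1}\Id\le S_i\le\Id,\qquad|S_i-S_j|\le K|a_i-a_j|,\qquad|S_iA(a_i,\omega)-A(a_i,\omega)^*S_i|\le\eps .$$

\begin{prop}\label{propapp}
i) There is a symmetrizer on $X$ which is Lipschitz in $a$ if and only if $\mathcal P(K,0)$ holds for some $K$.

ii) If the $A_j$ are real analytic and $\mathcal P(C\log^2\eps,\eps)$ holds for some $C$ and all small $\eps>0$, then $\mathcal P(K,0)$ holds for some $K$.
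\end{prop}

The assumption of $ii)$ follows from \eqref{approx}, with $\lambda=\eps^{-2}$.

\begin{proof}
{\bf i)} The condition is clearly necessary. Conversely, for each $\omega$ apply the finiteness principle, in the real space of hermitian matrices, to
$$F(a)=\{S=S^*:\ K^{-1}\Id\le S\le\Id,\ SA(a,\omega)=A(a,\omega)^*S\}.$$
The resulting bounds are independent of $\omega$.

{\bf ii)} The function $\kappa(\eps)=\inf\{K\ge1:\mathcal P(K,\eps)\}$ is defined by a first order formula of the kind above, so $\kappa(\eps)\sim c\,\eps^{-\rho}$. Since $1\le\kappa(\eps)\le C\log^2\eps$, we have $\rho=0$. Hence $\mathcal P(K,\eps)$ holds for a fixed $K$ and all small $\eps>0$. For given $\omega$ and $a_1,\dots,a_n$, the matrices $S_i$ stay in a compact set, and letting $\eps\to0$ gives $\mathcal P(K,0)$.
\end{proof}

\begin{rem}\label{remalg}
\textup{Suppose that $\Omega=\RR^N$ and that the $A_j$ are polynomials with rational coefficients. The assertion that on every ball $\mathcal P(K,0)$ holds for some $K$ is a first order sentence about real numbers. By Theorem~\ref{thql} and the Tarski--Seidenberg theorem, there is therefore an algorithm which decides whether an isotropic system \eqref{ql} of this form is well posed.}
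\end{rem}

\end{document}
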